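\documentclass[12pt]{article}
\usepackage{a4,amssymb,amsmath}

\newtheorem{lem}{Lemma}
\newcommand{\bx}{\hspace*{\fill}$\square$}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}_2}
\begin{document}
\noindent
{\Large \bf Compact pluripolar cycles are analytic}\\
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{{\large Abstract.}} Let $X$ be a compact K\"ahler manifold of
dimension $n\geq 2$. We show that a compact topological submanifold of $X$ of
real codimension two, or any topological cycle of this codimension, is a
complex hypersurface as soon as it is pluripolar. No smoothness, graph structure
or finiteness of measure is assumed. More generally, a compact pluripolar set
supports a nonzero closed positive $(1,1)$-current exactly when its cohomology
in degree $2n-2$ is nonzero, and it contains a complex hypersurface when this
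group is nonzero and cyclic.

\section{Introduction}

A subset $E$ of a complex manifold is {\em pluripolar} if every point has a
connected neighbourhood $U$ with a plurisubharmonic function
$\varphi\not\equiv-\infty$ such that $\varphi=-\infty$ on $E\cap U$. A closed
set $S$ is {\em pseudoconcave} if $B\setminus S$ is pseudoconvex for every
coordinate ball $B$. A {\em complex hypersurface}, that is, an analytic subset
of pure codimension one, has both properties.

Wermer's construction [W] shows that these two properties do not force any
analytic structure. They do so for graphs. Hartogs [H] proved that a continuous
function with pseudoconcave graph is holomorphic. Shcherbina [Sh], answering a
question of Nishino, proved the same for pluripolar graphs, and also for
continuous multivalued graphs with a bounded number of sheets. Being a graph,
however, depends on the coordinates. The intrinsic question is the following.

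\vskip0.5cm

{\em Suppose that a pluripolar set has the topology of a complex hypersurface.
Must it be a complex hypersurface?}

\vskip0.5cm

We answer this question for compact sets in compact K\"ahler manifolds of any
dimension. The cohomology of a compact set is always \v{C}ech cohomology.

\paragraph{Theorem.} {\em Let $X$ be a connected compact K\"ahler manifold of
dimension $n\geq2$ and let $E\subset X$ be a compact pluripolar set. The
following conditions are equivalent:
\begin{itemize}
\item[\rm (i)] $H^{2n-2}(E,\Z)\neq0$;
\item[\rm (ii)] $E$ contains a nonempty compact pseudoconcave set;
\item[\rm (iii)] $E$ supports a nonzero closed positive $(1,1)$-current.
\end{itemize}
Suppose that they hold and that $H^{2n-2}(E,\Z)$ is finitely generated of rank
at most one. Then $E$ contains exactly one irreducible complex hypersurface $Z$,
and every closed positive $(1,1)$-current supported in $E$ is a multiple
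of $[Z]$.}

\vskip0.5cm

The hypothesis concerns one global cohomology group, and nothing is assumed
about the local structure of $E$.

By a {\em topological cycle of dimension $d$} we mean a space homeomorphic to a
finite simplicial complex which is a nonempty union of $d$-simplices, and in
which every $(d-1)$-simplex is a face of an even number of $d$-simplices. Every
compact complex hypersurface is a topological cycle of dimension $2n-2$, by the
triangulation theorem [L]. The Theorem gives the converse.

\paragraph{Corollary 1.} {\em Let $X$ be as above. Let $M\subset X$ be, in the
induced topology, a compact topological manifold without boundary of dimension
$2n-2$, or a topological cycle of dimension $2n-2$. Then $M$ is a complex
hypersurface if and only if it is pluripolar. In particular, if $X$ is
projective and $M$ is pluripolar, then $M$ is algebraic.}

\vskip0.5cm

The embedding of $M$ may be wild, and $M$ is not assumed to be orientable. In
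projective space the hypothesis can also be placed on the complement.

\paragraph{Corollary 2.} {\em Let $E\subset\PP^n$, $n\geq2$, be a nonempty
compact pluripolar set with Stein complement. If $H_1(\PP^n\setminus E,\Z)$ is
finite, then $E$ contains an irreducible algebraic hypersurface whose degree
divides the order of this group.}

\vskip0.5cm

The cohomological assumption in the last part of the Theorem is sharp in both
respects. In Section 4 we construct compact pluripolar sets $E\subset\PP^n$
which contain no hypersurface and have $H^{2n-2}(E,\Z)$ equal to $\Z^2$ or to
$\Z[1/2]$.

The main step is the implication (ii)$\Rightarrow$(iii). For a graph,
pseudoconcavity is enough, by the theorem of Hartogs. A general pseudoconcave
set may meet transversal discs in Cantor sets, and one has to distribute mass on
them in a way that is invariant under monodromy. We do this by solving a
Dirichlet problem outside thin neighbourhoods of the set. Pseudoconcavity gives
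an $L^2$ bound for the complex Hessian of the solution, and pluripolarity then
shows that the limit of the boundary terms is a closed current. Some smallness
is needed here. On a compact surface every compact pseudoconcave set carries a
positive $dd^c$-closed current [Si], but it need not carry a closed one. The
Levi-flat circle bundle defined by a cocompact Fuchsian group is an example.

\paragraph{Remark.} Earlier results of this kind assume either a graph structure
or some regularity. Ohsawa [O] treated $C^1$-submanifolds whose complement
carries a complete K\"ahler metric. Harvey and Shiffman [HS] treated rectifiable
cycles with complex tangent planes. Pseudoconcave graphs of higher codimension
and their subsets are studied in [PS] and [V]. Our proof of
(i)$\Rightarrow$(ii) adapts the argument with polynomial hulls in [Sh], which
builds on Alexander [A] and Browder [B]. The way the Levi form enters a boundary
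integral for the Dirichlet problem is familiar from the work of Levenberg and
Yamaguchi [LY] on Robin functions.

Our result is global, since the current is produced by integrating by parts over
$X$. It therefore does not contain the local theorem of [Sh], and the question
above is not settled here for germs of topological submanifolds.

\section{Preliminaries}

We write $\Delta$ for the unit disc and $d^c=i(\bar\partial-\partial)$, so that
$dd^c\log|f|=2\pi[\operatorname{div}f]$. The K\"ahler form $\omega$ of $X$ is
normalized by $\int_X\omega^n=1$. Homology has integer coefficients unless
otherwise stated. For a closed set $E$ and an open set $V$ in $X$ put
\[
G_V(E)=H_2(V,V\setminus E),\qquad G(E)=G_X(E).
\]
By duality [Sp, Ch.~6],
\begin{equation}\label{dual}
G(E)\cong H^{2n-2}(E,\Z).
\end{equation}
For a compact complex hypersurface this group is free, and its rank is the
number of irreducible components.

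A pluripolar subset of $\C^n$ lies in the $-\infty$ set of one plurisubharmonic
function $\varphi\not\equiv-\infty$ on $\C^n$ [J]. A polar subset of $\C$ has
zero length. Hence it misses almost every circle with a given centre, and almost
every circular arc joining two given points of its complement. We also use the
following standard facts.

\begin{lem}\label{facts}
Let $E\subset X$ be a compact pluripolar set and let $V\subset X$ be open and
connected.
\begin{itemize}
\item[\rm (a)] $E$ has measure zero and $V\setminus E$ is connected.
\item[\rm (b)] A holomorphic function on $V\setminus E$ which is locally bounded
on $V$ extends holomorphically to $V$.
\item[\rm (c)] There are smooth functions $\chi_k$ on $X$, each equal to $1$
near $E$, which tend to $0$ in the Sobolev space $W^{1,2}(X)$.
\end{itemize}
\end{lem}

For (a) and (b) see [D2, Ch.~I, \S5]. For (c), recall that
$\log(-\varphi)\in W^{1,2}_{\rm loc}$ if $\varphi<-1$ is plurisubharmonic and
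not identically $-\infty$. One patches the local functions
$\min\{1,k^{-1}\log(-\varphi)\}$ by a partition of unity and mollifies.

By (a), applied to small balls, a path with endpoints outside $E$ can be moved
off $E$ by a small homotopy. Therefore
\begin{equation}\label{h1}
H_1(V,V\setminus E)=0\qquad\mbox{for every open set }V\subset X.
\end{equation}
If $S\subset E$ is closed, the sequence of the triple
$(X,X\setminus S,X\setminus E)$ thus gives an exact sequence
\begin{equation}\label{triple}
G_{X\setminus S}(E)\longrightarrow G(E)\longrightarrow G(S)\longrightarrow0.
\end{equation}

Part (a) of the next lemma is [Sh, Lemma 2]. Part (b) is the integral form of
Browder's theorem, see [F]. The hat denotes the polynomial hull.

\begin{lem}\label{hull}
{\rm (a)} If $L\subset\C^2$ is compact and polynomially convex and
$K\subset\C^2$ is compact and pluripolar, then $\widehat{K\cup L}\setminus L$ is
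pluripolar.

\noindent{\rm (b)} If $Y\subset\C^2$ is compact and polynomially convex, then
$H_1(\C^2\setminus Y)=0$.
\end{lem}

We first show that a pluripolar set which avoids a Hartogs figure cannot be
linked.

\begin{lem}\label{hartogs}
Let $0<r<1$, and let $S$ be a closed pluripolar subset of
$\Delta^{n-1}_z\times\C_w$ contained in $\{\max_j|z_j|\geq r,\ |w|\leq1-r\}$.
Put $W=(\Delta^{n-1}\times\C)\setminus S$. Then $H_1(W)=0$.
\end{lem}

\paragraph{Proof.} Let $\varphi\not\equiv-\infty$ be plurisubharmonic on $\C^n$
with $\varphi=-\infty$ on $S$. Choose $w_0$ with
$\varphi(\cdot,w_0)\not\equiv-\infty$, and put
$\Sigma=\{z:\varphi(z,w_0)=-\infty\}$. For $z\notin\Sigma$ the fibre of $S$ over
$z$ is compact and polar, so the fibre of $W$ is connected.

We claim that $H_1(W)$ is generated by loops lying in fibres over points outside
$\Sigma$. Let $\gamma(t)=(z(t),w(t))$ be a loop in $W$. We may assume that
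$z(t)\notin\Sigma$ for all $t$. Indeed, approximate $\gamma$ by a polygon whose
vertices do not lie over $\Sigma$. The projection of an edge lies in a complex
line which meets $\Sigma$ in a polar set, so it can be replaced by a nearby
circular arc missing $\Sigma$.

For each $t$, join $\gamma(t)$ to $(z(t),1)$ by a path in the fibre of $W$.
Since $W$ is open, such paths can be chosen continuously in $t$ on each interval
of a sufficiently fine subdivision. They give a homology between $\gamma$ and
the sum of the loop $(z(t),1)$ and finitely many loops in the fibres over the
subdivision points. The loop $(z(t),1)$ is contractible in
$\Delta^{n-1}\times\{1\}\subset W$. This proves the claim.

Now let $\gamma$ be a loop in the fibre of $W$ over $z_0\notin\Sigma$. We may
assume that $z_0\neq0$, since the fibre over $0$ is $\C$. Choose $\rho>1$ with
$\rho z_0\in\Delta^{n-1}$. In $\C^2_{\zeta,w}$ consider the sets
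\[
K=\{|\zeta|\geq1/\rho,\ (z_0/\zeta,w)\in S\},\qquad
L=\{|\zeta|\leq1/\rho,\ |w|\leq1-r\}.
\]
The set $K$ is compact because $S$ has no points near $\{z=0\}$. It is
pluripolar because $\varphi(z_0,w_0)>-\infty$. We regard $\gamma$ as a loop in
$\{\zeta=1\}\setminus K$.

Put $Y=\widehat{K\cup L}$. By Lemma \ref{hull}(a) there are values $\zeta_1$
arbitrarily close to $1$ for which $Y\cap\{\zeta=\zeta_1\}$ is polar. So a small
homotopy moves $\gamma$ off $Y$. By Lemma \ref{hull}(b) it then bounds in
$\C^2\setminus Y$, and hence in $\C^2\setminus(K\cup L)=O_1\cup O_2$, where
\[
O_1=\{|\zeta|>1/\rho\}\setminus K,\qquad O_2=\{|w|>1-r\}.
\]
By the Mayer--Vietoris sequence, $\gamma$ is homologous in $O_1$ to a cycle in
$O_1\cap O_2$. The map $(\zeta,w)\mapsto(z_0/\zeta,w)$ sends $O_1$ into $W$ and
$O_1\cap O_2$ into $\Delta^{n-1}\times\{|w|>1-r\}$. The first homology of the
last set is generated by the circle $\{0\}\times\{|w|=1\}$, which bounds in
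$\{0\}\times\C\subset W$. Hence $\gamma$ bounds in $W$. \bx

\vskip0.5cm

\begin{lem}\label{support}
Let $E\subset X$ be a compact pluripolar set with $G(E)\neq0$. Then $E$ contains
a nonempty compact pseudoconcave set.
\end{lem}

\paragraph{Proof.} Call an open set $V$ {\em negligible} if the map
$G_V(E)\to G(E)$ is zero. By (\ref{h1}) and the relative Mayer--Vietoris
sequence, the map $G_{V_1}(E)\oplus G_{V_2}(E)\to G_{V_1\cup V_2}(E)$ is onto.
Since chains have compact support, every union of negligible sets is negligible.
Let $X\setminus S$ be the largest negligible set. Then $S\subset E$, and $S$ is
nonempty because $G(E)\neq0$. By (\ref{triple}) the map $G(E)\to G(S)$ is an
isomorphism.

Let $P\subset X$ be a biholomorphic image of $\Delta^{n-1}\times\Delta$ such
that the image of a Hartogs figure $\{\max_j|z_j|<r\}\cup\{|w|>1-r\}$ misses
$S$. Then $P\setminus S$ is homotopy equivalent to a set $W$ as in Lemma
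\ref{hartogs}, so
\[
G_P(S)\cong H_1(P\setminus S)=0.
\]
The map $G_P(E)\to G(E)\cong G(S)$ factors through $G_P(S)$. Hence $P$ is
negligible, which means that $P\cap S=\emptyset$. By the characterization of
pseudoconvexity through Hartogs figures [FG, Ch.~II], the set $S$ is
pseudoconcave. \bx

\vskip0.5cm

In the next two lemmas $S\subset X$ is a nonempty compact set which is
pluripolar and pseudoconcave, and $\delta$ is the distance to $S$. The first
lemma is a version of a result of Takeuchi [T] and Elencwajg [E]. We include the
short patching argument.

\begin{lem}\label{exh}
There are a smooth function $\psi$ on $X\setminus S$ and a constant $A$ such
that $|\psi+\log\delta|\leq A$ and $dd^c\psi\geq-A\omega$.
\end{lem}

\paragraph{Proof.} Take finitely many triples of coordinate balls
$B_j''\Subset B_j'\Subset B_j$ such that the $B_j''$ cover $X$. Let
$e^{-\psi_j}$ be the Euclidean distance to the boundary of $B_j\setminus S$.
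Then $\psi_j$ is continuous and plurisubharmonic on $B_j\setminus S$. There is a
constant $a$ such that $|\psi_j+\log\delta|\leq a$ on $B_j'\setminus S$ for all
$j$.

Choose smooth functions $\theta_j\leq0$ on $X$, equal to $0$ on $B_j''$ and to
$-2a-1$ near $bB_j'$. Put
\[
\psi_0(x)=\max\{\psi_j(x)+\theta_j(x):\ x\in B_j'\}.
\]
Then $|\psi_0+\log\delta|\leq a$, and near $bB_j'$ the $j$-th term is smaller
than the maximum. So $\psi_0$ is continuous and $dd^c\psi_0\geq-C\omega$ for
some $C$. Richberg's theorem (see [D1]) gives a smooth $\psi$ with
$|\psi-\psi_0|\leq1$ and $dd^c\psi\geq-(C+1)\omega$. \bx

\vskip0.5cm

\begin{lem}\label{cap}
There is a constant $C$ such that, for all small $\varepsilon>0$ and all
Lipschitz functions $u\geq0$ on $X$ which vanish on
$\{\delta\leq\varepsilon\}$,
\[
\Big(\int_Xu\,\omega^n\Big)^2\leq C\log\frac1\varepsilon\int_X|du|^2\,\omega^n.
\]
\end{lem}

\paragraph{Proof.} Fix $x\in S$. In local coordinates, some complex line through
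$x$ meets $S$ in a polar set near $x$, and so contains a small circle centred at
$x$ which misses $S$. We can therefore choose coordinates $(z,w)$ centred at
$x$, defined near $\bar\Delta^{n-1}\times\{|w|\leq3\}$, such that $S$ misses
$\bar\Delta^{n-1}\times\{|w|=1\}$. The set of $z\in\Delta^{n-1}$ for which
$\{z\}\times\bar\Delta$ misses $S$ is open. It is closed by the continuity
principle, and it does not contain $0$. So it is empty.

Fix $z$ and a point $(z,b)\in S$ with $|b|<1$. The function $u(z,\cdot)$
vanishes on the disc $|w-b|\leq c\varepsilon$, where $c>0$ depends only on the
coordinates. Hence its mean value on any circle $|w-b|=s\leq2$ is at most
\[
\frac1{2\pi}\int_{c\varepsilon<|w-b|<2}\frac{|\nabla_wu|}{|w-b|}\ \leq\
\Big(\frac1{2\pi}\log\frac2{c\varepsilon}\Big)^{1/2}
\Big(\int_{|w|<3}|\nabla_wu|^2\Big)^{1/2}.
\]
These circles cover $\Delta$. Integrating in $s$ and then in $z$, we find that
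the integral of $u$ over $\Delta^{n-1}\times\Delta$ is at most
$C(\log\frac1\varepsilon)^{1/2}\|du\|_{L^2(X)}$. By the Poincar\'e inequality on
$X$, the mean values of $u$ over this polydisc and over $X$ differ by at most
$C\|du\|_{L^2(X)}$. \bx

\vskip0.5cm

Finally, let $T$ be a closed positive $(1,1)$-current supported in a compact
pluripolar set $E$. Patching local potentials, we write $T=\theta+dd^cv$, where
$\theta$ is a smooth closed real form and $v$ is smooth outside $E$. For a
smooth $2$-chain $\sigma$ with boundary in $X\setminus E$ put
\[
p_T(\sigma)=\int_\sigma\theta+\int_{\partial\sigma}d^cv.
\]
By Stokes' formula this vanishes on boundaries and on chains in $X\setminus E$.
So it defines a homomorphism $p_T:G(E)\to\R$.

\begin{lem}\label{periods}
If $p_T(G(E))\subset2\pi\Z$, then $T=2\pi[D]$ for an effective divisor $D$. If
$p_T=0$, then $T=0$.
\end{lem}

\paragraph{Proof.} On a coordinate ball $B$ write $\theta=dd^ch$ with $h$
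smooth. The function $\varphi=h+v$ is a plurisubharmonic potential of $T$, and
it is pluriharmonic on the connected set $B\setminus E$. A loop $\gamma$ in
$B\setminus E$ bounds a chain $\sigma$ in $B$, and
$\int_\gamma d^c\varphi=p_T(\sigma)\in2\pi\Z$. Therefore
\[
f=\exp\Big(\varphi+i\int d^c\varphi\Big)
\]
is a single-valued holomorphic function on $B\setminus E$. Since $|f|=e^\varphi$
is locally bounded on $B$, the function $f$ extends to $B$ by Lemma
\ref{facts}(b). Then $T=dd^c\log|f|=2\pi[\operatorname{div}f]$ on $B$.

If $p_T=0$, this applies to $\lambda T$ for every $\lambda>0$. The
multiplicities of a divisor are integers, so $T=0$. \bx

\section{Proof of Theorem and Corollaries}

\paragraph{Proof of Theorem.} In view of (\ref{dual}), the implication
(i)$\Rightarrow$(ii) is Lemma \ref{support}, and (iii)$\Rightarrow$(i) follows
from the last assertion of Lemma \ref{periods}. Two statements remain.

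\paragraph{{\it 1. Construction of the current.}} Assume (ii). Let $S\subset E$
be a nonempty compact pseudoconcave set, and take $\psi$ and $A$ from Lemma
\ref{exh}. The function $\psi$ is an exhaustion of $X\setminus S$, so its
regular values form an open set of full measure.

For a real $(1,1)$-form $\Theta$ with eigenvalues $\lambda_j$ with respect to
$\omega$, put $\operatorname{tr}\Theta=\sum\lambda_j$ and
$|\Theta|^2=\sum\lambda_j^2$. Then
\begin{equation}\label{alg}
n\,\Theta\wedge\omega^{n-1}=(\operatorname{tr}\Theta)\,\omega^n,\qquad
n(n-1)\,\Theta^2\wedge\omega^{n-2}
=\big((\operatorname{tr}\Theta)^2-|\Theta|^2\big)\,\omega^n.
\end{equation}
The operator $u\mapsto\operatorname{tr}dd^cu$ is a positive multiple of the
Laplacian. We normalize the norm of $1$-forms by
$|du|^2=\operatorname{tr}(du\wedge d^cu)$.

For a large regular value $t$ put $\Omega_t=\{\psi<t\}$, and let $u_t$ be the
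solution of the Dirichlet problem
\begin{equation}\label{dir}
\operatorname{tr}dd^cu_t=-1\ \mbox{ in }\Omega_t,\qquad
u_t=0\ \mbox{ on }b\Omega_t.
\end{equation}
It exists because every component of $\Omega_t$ has nonempty boundary. It is
positive in $\Omega_t$ and smooth up to the boundary. By the Hopf lemma,
\begin{equation}\label{hopf}
u_t=g\,(t-\psi)\quad\mbox{near }b\Omega_t,
\end{equation}
where $g=g_t$ is smooth and positive. We extend $u_t$ by zero to a Lipschitz
function on $X$. Let $\Theta_t$ be the form equal to $dd^cu_t$ in $\Omega_t$ and
to $0$ elsewhere, and put
\[
I(t)=\int_Xu_t\,\omega^n.
\]
By the maximum principle, $I$ is an increasing function on the set of large
regular values.

\begin{lem}\label{bochner}
At every large regular value $t$ the function $I$ is differentiable, and
\[
\int_X|\Theta_t|^2\,\omega^n\leq1+(n-1)A\,I'(t).
\]
\end{lem}

\paragraph{Proof.} Write $u=u_t$. By (\ref{hopf}), the pull-backs of $d^cu$ and
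$dd^cu$ to $b\Omega_t$ are
\[
d^cu=-g\,d^c\psi,\qquad dd^cu=-g\,dd^c\psi-dg\wedge d^c\psi.
\]
Since $\omega$ is closed, Stokes' formula gives
\[
\int_{\Omega_t}(dd^cu)^2\wedge\omega^{n-2}
=\int_{b\Omega_t}d^cu\wedge dd^cu\wedge\omega^{n-2}
=\int_{b\Omega_t}g^2\,d^c\psi\wedge dd^c\psi\wedge\omega^{n-2}.
\]
If $\eta\geq0$ is a $(1,1)$-form, then
$d\psi\wedge d^c\psi\wedge\eta\wedge\omega^{n-2}\geq0$. This says that
$d^c\psi\wedge\eta\wedge\omega^{n-2}$ is nonnegative on the oriented boundary
$b\Omega_t$. Take $\eta=dd^c\psi+A\omega$. Together with (\ref{alg}) and
(\ref{dir}), we obtain
\begin{equation}\label{est}
\int_X|\Theta_t|^2\,\omega^n\leq
1+n(n-1)A\int_{b\Omega_t}g^2\,d^c\psi\wedge\omega^{n-1}.
\end{equation}

The last integral is identified by Hadamard's variational formula. On an
interval of regular values the domains $\Omega_t$ vary smoothly, and hence so do
the solutions $u_t$. The derivative $\dot u=\partial u_t/\partial t$ is harmonic
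in $\Omega_t$, and (\ref{hopf}) shows that $\dot u=g$ on $b\Omega_t$. Since $u$
vanishes on $b\Omega_t$, Green's formula gives
\begin{align*}
I'(t)=\int_{\Omega_t}\dot u\,\omega^n
&=-n\int_{\Omega_t}(\dot u\,dd^cu-u\,dd^c\dot u)\wedge\omega^{n-1}\\
&=-n\int_{b\Omega_t}\dot u\,d^cu\wedge\omega^{n-1}
=n\int_{b\Omega_t}g^2\,d^c\psi\wedge\omega^{n-1}.
\end{align*}
Inserting this in (\ref{est}) proves the lemma. \bx

\vskip0.5cm

Integration by parts in (\ref{dir}) gives $\int_X|du_t|^2\,\omega^n=I(t)$. The
function $u_t$ vanishes on $\{\delta\leq e^{-t-A}\}$. Lemma \ref{cap} therefore
yields $I(t)^2\leq C(t+A)I(t)$, that is,
\[
I(t)\leq C(t+A).
\]
Since $I$ is increasing and almost all values are regular, the inequality
$I'(t)>2C$ cannot hold at all large regular values. So there are regular values
$t_j\to\infty$ with $I'(t_j)\leq2C$. By Lemma \ref{bochner}, the forms
$\Theta_{t_j}$ are bounded in $L^2(X)$.

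Consider the currents
\[
T_t=dd^cu_t-\Theta_t
\]
on $X$. The current $T_t$ is supported in $b\Omega_t$, and it is positive.
Indeed, extend $g$ smoothly across $b\Omega_t$ and put $\tilde u=g(t-\psi)$.
Then $u_t=\max\{\tilde u,0\}$ near $b\Omega_t$. If $m_k$ are standard smooth
convex regularizations of $\max\{\cdot,0\}$, then $T_t$ is the limit of the
positive forms $m_k''(\tilde u)\,d\tilde u\wedge d^c\tilde u$. The mass of $T_t$
is
\[
\int_XT_t\wedge\omega^{n-1}=-\int_X\Theta_t\wedge\omega^{n-1}
=\frac1n\int_{\Omega_t}\omega^n,
\]
and this tends to $1/n$ as $t\to\infty$.

After passing to a subsequence, $T_{t_j}$ converges weakly to a positive
$(1,1)$-current $T$, and $\Theta_{t_j}$ converges weakly in $L^2(X)$ to a form
$\Theta$. The current $T$ has mass $1/n$ and is supported in $S$. The sum
$T+\Theta$ is the limit of the exact currents $dd^cu_{t_j}$, so
\[
dT=-d\Theta.
\]
In particular $d\Theta$ is supported in $S$. Let $\chi_k$ be the functions given
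by Lemma \ref{facts}(c) for the set $S$. For every smooth $(2n-3)$-form $\beta$,
\[
|\langle d\Theta,\beta\rangle|=|\langle d\Theta,\chi_k\beta\rangle|
=\Big|\int_X\Theta\wedge d(\chi_k\beta)\Big|
\leq C_\beta\,\|\Theta\|_{L^2}\,\|\chi_k\|_{W^{1,2}}\longrightarrow0.
\]
Hence $d\Theta=0$, and $T$ is closed. This proves (iii).

\paragraph{{\it 2. The case of rank one.}} Assume (iii), and assume that $G(E)$
is finitely generated of rank at most one. Let $T\neq0$ be any closed positive
$(1,1)$-current supported in $E$. The group $p_T(G(E))\subset\R$ is finitely
generated and torsion free, and it has rank at most one. It is nonzero by Lemma
\ref{periods}. So it equals $a\Z$ for some $a>0$. Applying Lemma \ref{periods}
to $2\pi T/a$, we get $T=a[D]$, where $D$ is a nonzero effective divisor
supported in $E$.

If $E$ contained two distinct irreducible hypersurfaces $Z$ and $Z'$, then by
(\ref{triple}) the group $G(E)$ would map onto $G(Z\cup Z')\cong\Z^2$. This is
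impossible. Hence $E$ contains exactly one irreducible hypersurface $Z$, and $T$
is a multiple of $[Z]$. The Theorem is proved. \bx

\paragraph{Proof of Corollary 1.} Complex hypersurfaces are pluripolar.
Conversely, let $M$ be pluripolar and put $d=2n-2$. We show that $M$ is a finite
union of compact sets $M_0$ with the following two properties:
\begin{itemize}
\item[(a)] $H^d(M_0,\Z)$ is nonzero and finitely generated of rank at most one;
\item[(b)] $H^d(Z,\F)=0$ for every closed subset $Z\neq M_0$ of $M_0$.
\end{itemize}
This is enough. By (a) and the Theorem, $M_0$ contains a complex hypersurface
$Z$. Since $H^d(Z,\F)\neq0$, property (b) gives $Z=M_0$. The last assertion of
the Corollary is then Chow's theorem.

If $M$ is a manifold, we take its connected components. Then $H^d(M_0,\Z)$ is
$\Z$ or $\Z/2\Z$, and by duality in $M_0$ we have
$H^d(Z,\F)\cong H_0(M_0,M_0\setminus Z;\F)=0$.

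If $M$ is a topological cycle, its $d$-simplices form a cycle modulo $2$. Split
this set of simplices into nonzero cycles modulo $2$ which are minimal under
inclusion, and let $M_0$ be the support of one of them. By minimality
$H_d(M_0,\F)=\F$. Since $M_0$ has dimension $d$, we get
$H^d(M_0,\Z)\otimes\F\cong H^d(M_0,\F)\cong\F$, which implies (a). A closed
subset $Z\neq M_0$ lies in a polyhedron $M_1$ obtained from $M_0$ by removing a
small open simplex from the interior of a $d$-simplex. By minimality again,
$H_d(M_1,\F)=0$. The restriction $H^d(M_1,\F)\to H^d(Z,\F)$ is onto because
$\dim M_1=d$. This gives (b). \bx

\paragraph{Proof of Corollary 2.} The set $E$ is pseudoconcave, so condition
(ii) holds. The exact sequence
\[
\Z=H_2(\PP^n)\longrightarrow G(E)\longrightarrow H_1(\PP^n\setminus E)
\longrightarrow0
\]
shows that $G(E)$ is finitely generated of rank at most one. By the Theorem, $E$
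contains an irreducible hypersurface $Z$. By (\ref{h1}) the group
$H_1(\PP^n\setminus E)$ maps onto $H_1(\PP^n\setminus Z)$, which is cyclic of
order $\deg Z$. \bx

\section{Example}

We construct a compact pluripolar set $E\subset\PP^n$, $n\geq2$, which has the
same top cohomology as a union of two irreducible hypersurfaces and contains no
hypersurface. As in Wermer's example [W], it is a limit of hypersurfaces of
increasing degree.

\paragraph{Construction of the set $E$.} Let $d_0=d_1=1$ and
$d_{k+1}=d_k+d_{k-1}$. We choose homogeneous polynomials $F_k$ of degree $d_k$
which define smooth hypersurfaces $Z_k$, and compact sets $N_k$. We start with
two independent linear forms $F_0$, $F_1$ and with $N_0=\PP^n$.

Let $k\geq1$. Suppose that $F_k$ and $N_{k-1}$ have been chosen and that
$C_k=Z_k\cup Z_{k-1}$ lies in the interior of $N_{k-1}$. Put
\[
\varphi_k=\frac1{d_{k+1}}\log\frac{|F_k(z)F_{k-1}(z)|}{|z|^{d_{k+1}}}-c_k,
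\]
where the constant $c_k$ is such that $\max\varphi_k=0$. Choose small closed
holomorphic discs $D_k'$ and $D_k''$, each meeting $C_k$ only at its centre and
transversally, the first at a point of $Z_k\setminus Z_{k-1}$ and the second at
a point of $Z_{k-1}\setminus Z_k$.

Let $N_k$ be a compact regular neighbourhood of $C_k$. We take it so small that
it lies in the interior of $N_{k-1}$ and in $\{\varphi_k<-2^k\}$, and misses the
boundaries of the two discs. Finally, let $F_{k+1}$ be a generic polynomial of
degree $d_{k+1}$ close to $F_kF_{k-1}$. If it is close enough, then $Z_{k+1}$
lies in the interior of $N_k$ and, by Rouch\'e's theorem, has intersection
number $1$ with each disc. Put
\[
E=\bigcap_{k\geq1}N_k.
\]

The functions $\varphi_k$ have maximum $0$ and satisfy
$dd^c\varphi_k\geq-\omega_{FS}$, where $\omega_{FS}=dd^c\log|z|$. So they are
bounded in $L^1(\PP^n)$. Hence $\varphi=\sum_{k\geq1}2^{-k}\varphi_k$ is not
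identically $-\infty$ and satisfies $dd^c\varphi\geq-\omega_{FS}$. Since
$\varphi=-\infty$ on $E$, the set $E$ is pluripolar.

\paragraph{Claim 1.} $H^{2n-2}(E,\Z)\cong\Z^2$.

\paragraph{Proof.} The set $N_k$ deformation retracts onto $C_k$. So
$H_{2n-2}(N_k)$ is free with basis $[Z_k]$, $[Z_{k-1}]$, and $H^{2n-2}(N_k,\Z)$
is its dual. The coordinates of a class in this basis are its intersection
numbers with $D_k'$ and $D_k''$. Hence the inclusion $N_{k+1}\subset N_k$ acts
by
\[
[Z_{k+1}]\longmapsto[Z_k]+[Z_{k-1}],\qquad[Z_k]\longmapsto[Z_k],
\]
which is an isomorphism. The claim follows from the continuity of \v{C}ech
cohomology. \bx

\paragraph{Claim 2.} {\it The set $E$ contains no complex hypersurface.}

\paragraph{Proof.} Suppose that $Z\subset E$ is a hypersurface. In $N_k$ we have
$[Z]=a_k[Z_k]+b_k[Z_{k-1}]$. The integers $a_k$ and $b_k$ are the intersection
numbers of $Z$ with holomorphic discs whose boundaries miss $Z$, so they are
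nonnegative. Since $\deg Z=a_kd_k+b_kd_{k-1}$ is positive, we get
$\deg Z\geq d_{k-1}$ for every $k$. This is impossible, because $d_k\to\infty$.
\bx

\vskip0.5cm

The same construction can be carried out with $C_k=Z_k$, with one disc at each
step, and with $F_{k+1}$ close to $F_k^2$. Then $[Z_{k+1}]=2[Z_k]$ in $N_k$. The
resulting compact pluripolar set has $H^{2n-2}(E,\Z)\cong\Z[1/2]$, and it
contains no hypersurface by the proof of Claim 2. Thus neither the bound on the
rank nor finite generation can be omitted from the Theorem.

\end{document}
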